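\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage[hscale=0.72,vscale=0.77,centering]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setting}[theorem]{Setting}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
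\newcommand{\cI}{\mathcal{I}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title{Extending morphisms from ample subvarieties beyond Sommese's bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $Y$ be a smooth ample subvariety of codimension $r$ of a complex projective manifold $X$.
Sommese's conjecture is about extending to $X$ the morphisms $Y \to Z$ of relative dimension
greater than $r$. We treat all morphisms of relative dimension at least $r$, with no condition
on the fibers. In relative dimension $r$ the only obstruction is an intersection number. It
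vanishes unless $Z$ is uniruled of dimension at least $r-1$, and for a smooth morphism it
vanishes unless $Z$ is moreover a projective space. In any positive relative dimension,
extendability is equivalent to the nefness of one line bundle.
\end{abstract}

\maketitle

\section{Introduction}

Our starting point is a conjecture of Sommese. He stated it in \cite{Som76} for zero loci of
regular sections of ample vector bundles, and de Fernex and Lau \cite{dFL19,dFL20} reformulated
it for ample subvarieties in the sense of Ottem \cite{Ott12}.

\begin{conjecture}
\label{conj}
Let $Y$ be a smooth ample subvariety of codimension $r$ of a complex projective manifold $X$.
If $\pi \colon Y \to Z$ is a morphism onto a projective variety and $\dim Y - \dim Z > r$,
then $\pi$ is the restriction of a unique morphism $X \to Z$.
\end{conjecture}

Sommese proved the case $r=1$. For ample divisors, attention then moved to the boundary case of
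relative dimension one, where extension can fail. We refer to \cite{BI09} for a survey and to
\cite{Lit18} for general extension theorems. The case of $\PP^1$-bundles was completed by
Litt and Liu \cite{Lit17,Liu19}.

In higher codimension, Beltrametti, de Fernex and Lanteri \cite{BdFL08} extended rationally
connected fibrations as rational maps, and extended extremal contractions under an unsplitness
hypothesis. De Fernex and Lau proved the conjecture in several cases involving abelian and toric
varieties \cite{dFL19}. In \cite{dFL20}, the work closest to ours, they proved it when $\pi$ has
rationally connected fibers and is smooth or mildly singular.

The purpose of this paper is to go past the range of the conjecture, in any codimension and for
arbitrary fibers. The first result contains Conjecture~\ref{conj}, but its main content is the
boundary case $\dim Y - \dim Z = r$.

\begin{introtheorem}[cf.\ Corollary~\ref{cor:small-base} and Theorem~\ref{th:base}]
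\label{thA}
Let $Y$ be a smooth ample subvariety of codimension $r$ of a complex projective manifold $X$,
and let $\pi \colon Y \to Z$ be a morphism onto a projective variety, with
\[
\dim Y - \dim Z \ge r.
\]
Then $\pi$ has a unique extension $X \to Z$, except possibly when $\dim Y - \dim Z = r$ and $Z$
is a uniruled variety of dimension at least $r-1$. If $\pi$ is smooth and does not extend,
then moreover $Z$ is a projective space.
\end{introtheorem}

For smooth morphisms this list of exceptional targets is exact. For every $r$ and every positive
$d \ge r-1$, some $\PP^r$-bundle over $\PP^d$ fails to extend (Example~\ref{eg}).

The cases left out by Theorem~\ref{thA} are decided by one number. Say that a line bundle $L$
on $X$ \emph{supports} $\pi$ if $L|_Y$ is the pull-back of an ample line bundle on $Z$. Such an
$L$ must exist if $\pi$ extends, and by \cite{dFL19} it always exists when $\dim Y \ge 3$.

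\begin{introtheorem}[cf.\ Theorem~\ref{th:boundary}]
\label{thB}
In the situation of Theorem~\ref{thA}, assume that $\dim Y - \dim Z = r$ and $\dim Z \ge 1$,
and let $L$ support $\pi$. Then
\[
(-1)^r \, (L^{\dim X}) \ge 0,
\]
and equality holds if and only if $\pi$ extends to $X$.
\end{introtheorem}

Behind this is a criterion in which the codimension plays no role.

\begin{introtheorem}[cf.\ Theorem~\ref{th:criterion}]
\label{thC}
Let $Y$ be a smooth ample subvariety of a complex projective manifold $X$, let
$\pi \colon Y \to Z$ be a morphism onto a projective variety with $0 < \dim Z < \dim Y$, and let
$L$ support $\pi$. Then $\pi$ extends to $X$ if and only if $L$ is nef.
\end{introtheorem}

When $X$ is rational homogeneous we obtain the optimal bound in all relative dimensions: $\pi$
extends if $\dim Y - \dim Z > \min\{r, \dim Z + 1\}$ (Corollary~\ref{cor:homogeneous}). We do
not prove this bound for arbitrary $X$. What is missing is the range
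$\dim Z + 2 \le \dim Y - \dim Z < r$.

Instead of deforming rational curves, we compare two estimates on the cohomology of the powers
of $L$. Put $d = \dim Z$. Section~\ref{s:obstruction} shows that if $\pi$ does not extend, then
$h^0(X,H \otimes L^m) = O(m^{d-1})$ for every line bundle $H$. Section~\ref{s:extension} shows
that this number grows like $m^d$ for some $H$, provided that no cohomology group grows faster
than $m^d$. In the boundary case only $H^r$ can grow faster, and Riemann--Roch detects whether
it does. The restrictions on the geometry of $Z$ come from a vanishing theorem for partially
ample line bundles, proved in Section~\ref{s:base}.

\section{Ample subvarieties and morphisms that do not extend}

We work over $\C$, and varieties are integral. We write $\PP(\cE)$ for the space of rank one
quotients of $\cE$, and $S^k\cE$ for the symmetric powers. For ample and $\Q$-twisted vector
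bundles we follow \cite[Chapter~6]{Laz04}. In estimates such as $O(m^d)$, the integer $m$ tends to
$+\infty$ and everything else is fixed.

\begin{definition}[\cite{Tot13,Ott12}]
A line bundle $M$ on a projective scheme is \emph{$q$-ample} if, for each coherent sheaf $\cG$,
the groups $H^i(\cG \otimes M^m)$ with $i > q$ vanish for $m \gg 0$. A subvariety
$Y \subset X$ of codimension $r \ge 1$ is \emph{ample} if $\cO(E)$ is $(r-1)$-ample, where $E$
is the exceptional divisor on the blow-up of $Y$.
\end{definition}

We need the following facts. Here $\cI$ is the ideal of $Y$, the subscheme $Y_k \subset X$ is
defined by $\cI^{k+1}$, and $\widehat X$ is the formal completion of $X$ along $Y$.

\begin{theorem}[{\cite[Section~5]{Ott12}}]
\label{th:Ottem}
Let $Y$ be a smooth ample subvariety of codimension $r$ and positive dimension in a projective
manifold $X$.
\begin{enumerate}
\item The normal bundle of $Y$ is ample, and $Y$ meets every subvariety of dimension $\ge r$.
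\item $H^i(X,\cG) \cong \varprojlim_k H^i(Y_k,\cG|_{Y_k})$ for $\cG$ locally free and
$i < \dim Y$.
\item $H^i(X,\Q) \to H^i(Y,\Q)$ is injective for $i \le \dim Y$.
\item Formal rational functions along $Y$ are rational, that is, $K(\widehat X) = K(X)$.
\end{enumerate}
\end{theorem}

\begin{theorem}[{\cite[Theorem~A]{dFL19}}]
\label{th:Pic}
For $X$ and $Y$ as above, the kernel of $\Pic(X) \to \Pic(Y)$ is zero when $\dim Y \ge 2$, and
its cokernel is finite when $\dim Y \ge 3$.
\end{theorem}

A morphism to a point extends trivially, so we fix the following notation.

\begin{setting}
\label{set}
$X$ is a projective manifold of dimension $N$, and $Y \subset X$ is a smooth ample subvariety of
codimension $r$ with normal bundle $\cN$. The morphism $\pi \colon Y \to Z$ is onto a projective
variety, and
\[
d = \dim Z \ge 1, \qquad n = \dim Y - \dim Z \ge 1.
\]
Thus $N = n + d + r$.
\end{setting}

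By Theorem~\ref{th:Pic}, a line bundle $L$ supporting $\pi$ exists if $\dim Y \ge 3$. If
$L|_Y \cong \pi^*A$ and $\pi$ has an extension $\tilde\pi$, then $L \cong \tilde\pi^*A$ by the
same theorem. Let $\pi' \colon Y \to Z'$ be the Stein factorization of $\pi$. A line bundle
supporting $\pi$ also supports $\pi'$, and $\pi$ extends if $\pi'$ does.

The next example follows the idea of \cite[Section~3]{BI09} and \cite[Example~2.5]{dFL20},
which is to embed a product of projective spaces fiberwise in a projective bundle. We give a
separate construction, because the first Chern classes in the exact sequence printed in the
latter reference do not add up.

\begin{example}
\label{eg}
Let $n,d,r$ be positive integers with $n \le \min\{r,d+1\}$, and fix $a \ge d+r$. Let $\Phi$ be a
general $(d+r+1) \times (d+1)$ matrix of forms of degree $a$ on $\PP^n$. Its degeneracy locus
has expected codimension $r+1 > n$, so there is an exact sequence of vector bundles
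\[
0 \to \cO_{\PP^n}(-a)^{\oplus d+1} \xrightarrow{\ \Phi\ } \cO_{\PP^n}^{\oplus d+r+1} \to \cQ \to 0.
\]

The bundle $\cQ$ is ample if the induced map $\PP(\cQ) \to \PP^{d+r}$ is finite. This means that
for each row vector $\xi \ne 0$, the $d+1$ entries of $\xi\Phi$ have finitely many common zeros.
If forms $f_1,\dots,f_{d+1}$ have infinitely many common zeros, then some $f_i$ with $i \le n$
vanishes on a positive-dimensional component of $\{f_1 = \dots = f_{i-1} = 0\}$. This imposes at
least $a+1$ conditions on $f_i$. Since $[\xi]$ depends on $d+r < a+1$ parameters, $\cQ$ is ample.

Let $X = \PP^n \times \PP^{d+r}$, and let $Y$ be the set of pairs $(x,[v])$ with $v$ in the image
of $\Phi(x)$. Then $Y \cong \PP^n \times \PP^d$ is the zero scheme of a regular section of the
ample bundle $\cQ \boxtimes \cO(1)$. Hence it is ample of codimension $r$
\cite[Proposition~4.5]{Ott12}. The projection $Y \to \PP^d$ does not extend, since a morphism
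$X \to \PP^d$ is constant on each $\{x\} \times \PP^{d+r}$. It is supported by
$L = \cO_X(-a,1)$, and $(L^N) = \binom{N}{n}(-a)^n$.
\end{example}

\section{The obstruction to extension}
\label{s:obstruction}

As in \cite{Lit18,dFL19}, we try to extend $\pi$ over the thickenings $Y_k$. The first lemma
shows that an obstruction is always visible on the general fiber.

\begin{lemma}
\label{l:torsion-free}
In Setting~\ref{set}, let $\cV$ be a vector bundle on $Y$ with ample dual. Then $\pi_*\cV = 0$
and $R^1\pi_*\cV$ is torsion free.
\end{lemma}

\begin{proof}
The first assertion holds because $Y$ is covered by curves contracted by $\pi$. For the second,
let $Z^\circ \subset Z$ be an affine open set, let $h \ne 0$ be a regular function on it, and let
$D_0$ be the divisor of $h \circ \pi$ on $Y^\circ = \pi^{-1}(Z^\circ)$. The kernel of $h$ on
$H^1(Y^\circ,\cV)$ is a quotient of $H^0(Y^\circ,\cV(D_0)/\cV)$. We show that this group is zero.

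A nonzero element is given locally by rational sections of $\cV$ modulo regular ones. It has a
polar divisor $D$ with $0 < D \le D_0$, and it induces a nonzero section of $\cV(D)|_\Gamma$ for
every component $\Gamma$ of $D$. Choose $c > 0$ and such a component $\Gamma$ so that $cD_0 - D$
is effective and does not contain $\Gamma$. Since $\dim\pi(\Gamma) < d$, a general point of
$\Gamma$ lies on a complete curve $C \subset \Gamma$ contracted by $\pi$. Then
$D \cdot C \le cD_0 \cdot C = 0$. So $\cV(D)|_C$ has ample dual and a nonzero section, which is
impossible.
\end{proof}

\begin{proposition}
\label{p:obstruction}
In Setting~\ref{set}, $\pi$ has at most one extension to $X$. If $\pi_*\cO_Y = \cO_Z$ and $\pi$
does not extend, then there is $k \ge 1$ such that $\pi_*\cO_{Y_{k-1}} = \cO_Z$ and the
connecting map of the sequence
\[
0 \to S^k\cN^* \to \cO_{Y_k} \to \cO_{Y_{k-1}} \to 0
\]
is a nonzero derivation $\cO_Z \to R^1\pi_*S^k\cN^*$. The corresponding homomorphism
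\[
\theta \colon \Omega_Z \to R^1\pi_*S^k\cN^*
\]
is nonzero at the generic point of $Z$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:torsion-free}, the sheaves $\pi_*\cO_{Y_k}$ form a decreasing chain of
subalgebras of $\pi_*\cO_Y$. Two extensions of $\pi$ therefore agree on every $Y_k$, hence on $X$.

Assume that $\pi_*\cO_Y = \cO_Z$. If the chain is not constant, let $k$ be the first index where
it drops. The connecting map is then nonzero, and the Leibniz rule is immediate on \v{C}ech
cocycles. The last assertion follows from Lemma~\ref{l:torsion-free}.

It remains to show that $\pi$ extends if the chain is constant. In this case $\pi$ extends to a
morphism $\widehat X \to Z$. A nonzero local function on $Z$ pulls back to a nonzerodivisor,
because it acts injectively on each $\cI^k/\cI^{k+1}$. We obtain an inclusion
$K(Z) \subset K(\widehat X) = K(X)$. For $y \in Y$ it sends $\cO_{Z,\pi(y)}$ into
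$K(X) \cap \cO_{\widehat X,y}$, which is $\cO_{X,y}$ by faithful flatness. So there is a rational
map $X \dashrightarrow Z$ that is regular along $Y$ and restricts to $\pi$.

We finish as in \cite{Som76}. Compose this map with a finite morphism $Z \to \PP^d$. The
indeterminacy locus of the composite is cut out by $d+1$ divisors, so it is empty or has
dimension at least $N-d-1 \ge r$. It is disjoint from $Y$, hence empty. Since $X$ is normal and
$Z \to \PP^d$ is finite, the map $X \dashrightarrow Z$ is a morphism.
\end{proof}

Next we show that a nonzero obstruction cuts down the number of sections. The model case is the
following. Let $\cE$ be an ample vector bundle on a projective manifold $F$ of positive
dimension. Let $k \ge 1$, and represent a class $\eta \in H^1(F,S^k\cE^*)$ by a cocycle
$(\eta_{\alpha\beta})$ on an affine cover $(U_\alpha)$. Glue the algebras
$(\Sym \cE^*)|_{U_\alpha}[t_\alpha]$ by the rule
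\[
t_\beta = t_\alpha + \eta_{\alpha\beta}.
\]
Giving degree $k$ to $t_\alpha$, we obtain a graded $\cO_F$-algebra
$\cA(\eta) = \bigoplus_j \cA(\eta)_j$. The use of invariants in the next proof is in the spirit
of Bogomolov \cite{Bog78}.

\begin{lemma}
\label{l:nullform}
If $\eta \ne 0$ and $H$ is a line bundle on $F$, then $H^0(F,\cA(\eta)_j \otimes H) = 0$ for
$j \gg 0$.
\end{lemma}

\begin{proof}
Small $\Q$-twists of $\cE$ are ample, so there is a constant $c > 0$ such that
\begin{equation}
\label{eq:slope}
H^0(F,S^w\cE^* \otimes H^a) = 0 \qquad\text{for } a \ge 1 \text{ and } w > ca.
\end{equation}
Let $s$ be a nonzero section of $\cA(\eta)_j \otimes H$. Write it on $U_\alpha$ as
$\sum_{i=0}^e s_it_\alpha^{e-i}$ with $s_0 \ne 0$, and put $w = j - ke$. Then $s_i$ is a local
section of $S^{w+ki}\cE^* \otimes H$. Neither $e$ nor $s_0$ depends on $\alpha$. Hence $w \le c$
by \eqref{eq:slope}, and $e$ is large when $j$ is large.

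Let $J$ be an $\mathrm{SL}_2$-invariant of binary forms of degree $e$, homogeneous of degree
$a > 0$ in the coefficients. It is unchanged by translations of the variable, and it has weight
$ae/2$ when $s_i$ is given weight $i$. So $J(s)$ is a global section of
$S^{aw + kae/2}\cE^* \otimes H^a$, and it vanishes if $e > 2c$.

By Hilbert's theorem on nullforms \cite[Proposition~4.1]{MFK94}, a binary form of degree $e$ on
which all these invariants vanish has a root of multiplicity $\mu > e/2$. Such a root is unique.
Thus $s$, as a polynomial in $t_\alpha$, has a root $u_\alpha$ of multiplicity $\mu$ in the
function field of the total space of $\cE$, and $u_\beta = u_\alpha + \eta_{\alpha\beta}$.

Write $s = s_0(t_\alpha - u_\alpha)^\mu g$ with $g$ monic. Suppose that $u_\alpha$ has a pole along
a prime divisor of the total space of $\cE|_{U_\alpha}$. Since the $s_i$ are regular, Gauss's
lemma shows that $s_0$ vanishes there to order at least $\mu$. However, $s_0$ is a section of
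$\cO(w) \otimes H$ on the projective completion $\PP(\cE^* \oplus \cO_F)$, with $0 \le w \le c$.
So the multiplicities of its divisor are bounded independently of $s$ and $j$. For $j \gg 0$ the
functions $u_\alpha$ are therefore regular. Their components of degree $k$ exhibit
$(\eta_{\alpha\beta})$ as a coboundary, a contradiction.
\end{proof}

\begin{proposition}
\label{p:few-sections}
In Setting~\ref{set}, let $L$ support $\pi$. If $\pi$ does not extend, then
$h^0(X,H \otimes L^m) = O(m^{d-1})$ for every line bundle $H$ on $X$.
\end{proposition}

\begin{proof}
By Stein factorization we may assume that $\pi_*\cO_Y = \cO_Z$. Take $k$ and $\theta$ from
Proposition~\ref{p:obstruction}. Let $z \in Z$ be a general point and $F$ the fiber over it.
Then $F$ is smooth and connected, and $L|_F$ is trivial. By generic base change, there are
regular parameters $z_1,\dots,z_d$ at $z$ such that
\[
\eta = \theta(dz_1)|_F \in H^1(F,S^k\cN^*|_F)
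\]
is nonzero.

View the $z_i$ as functions on $Y_{k-1}$ near $F$. Cover $F$ by small affine open subsets
$U_\alpha \subset X$, and lift $z_i$ to a function $t_{i,\alpha}$ on $U_\alpha$. The differences
$t_{i,\beta} - t_{i,\alpha}$ lie in $\cI^k$, and their images in $S^k\cN^*|_F$ represent
$\theta(dz_i)|_F$. Let $x_1,\dots,x_r$ be local equations of $Y$. Together with the
$t_{i,\alpha}$, they generate the ideal of $F$ and are part of a regular system of parameters at
each point of $F$.

Give weight $1$ to each $x_l$ and weight $k$ to each $t_{i,\alpha}$. Let $\cJ_j \subset \cO_X$ be
the ideal generated along $F$ by the monomials of weight at least $j$, and equal to $\cO_X$ away
from $F$. It does not depend on the chart. The $\cO_F$-algebra
$\cB = \bigoplus_j \cJ_j/\cJ_{j+1}$ is locally a polynomial algebra in the $x_l$ and the
$t_{i,\alpha}$. Filter it by the total degree in $t_{2,\alpha},\dots,t_{d,\alpha}$. This filtration
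is globally defined, and the associated graded algebra is $\cA(\eta)[t_2,\dots,t_d]$. So
Lemma~\ref{l:nullform} gives
\[
\sum_{j \le b} h^0(F,\cB_j \otimes H) = O(b^{d-1}) \qquad\text{as } b \to \infty.
\]

The divisors in $|H \otimes L^m|$ have degree $O(m)$, hence multiplicity $O(m)$ along $F$. A local
section of $\cJ_j$ has multiplicity at least $j/k$ along $F$. Thus there is a constant $C$ such that
$H^0(X,\cJ_j \otimes H \otimes L^m) = 0$ for $m \ge 1$ and $j > Cm$. It follows that
\[
h^0(X,H \otimes L^m) \le \sum_{j \le Cm} h^0(F,\cB_j \otimes H) = O(m^{d-1}). \qedhere
\]
\end{proof}

\section{Extending morphisms}
\label{s:extension}

The following criterion contains Theorem~\ref{thC}. Its last condition says that Nakayama's
numerical dimension $\kappa_\sigma(L)$ is at least $d$ \cite{Nak04}.

\begin{theorem}
\label{th:criterion}
In Setting~\ref{set}, let $L$ support $\pi$. The following are equivalent.
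\begin{enumerate}
\item[(a)] $\pi$ extends to a morphism $X \to Z$.
\item[(b)] $L$ is nef.
\item[(c)] $h^i(X,\cG \otimes L^m) = O(m^d)$ for every $i$ and every coherent sheaf $\cG$.
\item[(d)] $\limsup_m h^0(X,H \otimes L^m)/m^d > 0$ for some line bundle $H$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (a) holds, then $L$ is the pull-back of an ample line bundle on $Z$. This gives (b), and also
(c) by the Leray spectral sequence. By Proposition~\ref{p:few-sections}, (d) implies (a).

Assume (b), and let $H$ be ample. Some $d$-dimensional subvariety $V \subset Y$ satisfies
$(L^d \cdot V) > 0$. Since $V$ is a component of a complete intersection of members of a multiple
of $H$, nefness gives $(L^d \cdot H^{N-d}) > 0$. By Kodaira vanishing,
$h^0(X,\omega_X \otimes H^a \otimes L^m)$ is a polynomial in $a \ge 1$ and $m \ge 0$. By
Riemann--Roch, the coefficient of $m^d$ is nonzero for $a \gg 0$. This proves (d).

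Finally assume (c). Let $X' \to X$ be the blow-up of $Y$, with exceptional divisor $E$, and let
$H$ be very ample on $X'$. We keep the letter $L$ for its pull-back. By the Leray spectral
sequence, (c) also holds on $X'$. Call a smooth subvariety $W \subset X'$ \emph{admissible} if
$W \not\subset E$ and $W \cap E$ maps onto $Z$. In particular $\dim W \ge d+1$. We prove by
induction on $\dim W$ that for each admissible $W$ there is an integer $a$ with
\begin{equation}
\label{eq:large}
\liminf_m h^0(W,H^a \otimes L^m)/m^d > 0.
\end{equation}
The case $W = X'$ gives (d), since $H^a$ embeds in the pull-back of a line bundle on $X$.

Suppose that $\dim W = d+1$, and let $V = E|_W$. Then $L|_V$ is nef and
$v = (L^d \cdot V)/d!$ is positive. By Riemann--Roch and \cite[Theorem~1.4.40]{Laz04}, for each $j$
we have
\[
(h^0 - h^1)(V,L^m(jV)|_V) = vm^d + O(m^{d-1}).
\]
The function $h^0 - h^1$ is superadditive on short exact sequences. Hence, for fixed $\ell \ge 1$,
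\[
h^0(W,L^m(\ell V)) \ge \ell v m^d - h^1(W,L^m) + O(m^{d-1}).
\]
By (c), the right-hand side grows like $m^d$ once $\ell$ is large. As $\cO_W(\ell V)$ embeds in a
power of $H|_W$, we obtain \eqref{eq:large}.

Suppose now that $\dim W \ge d+2$. Take a general pencil $(W_t)$ of hyperplane sections of $W$. Its
general member is admissible. Let $\mu \colon \widetilde W \to W$ be the blow-up of the base locus
and $g \colon \widetilde W \to \PP^1$ the induced morphism, and put
\[
\cF_{a,m} = g_*\mu^*(H^a \otimes L^m).
\]
For very general $t$ we have $\rk\cF_{a,m} = h^0(W_t,H^a \otimes L^m)$ for all $a$ and $m$. By
induction, there are $a$ and $\varepsilon > 0$ such that $\rk\cF_{a,m} \ge \varepsilon m^d$ for
$m \gg 0$. On the other hand,
\[
h^1(\PP^1,\cF_{a,m}) \le h^1(\widetilde W,\mu^*(H^a \otimes L^m)) = h^1(W,H^a \otimes L^m) = O(m^d).
\]
Since $g^*\cO(1) \subset \mu^*H$, Riemann--Roch on $\PP^1$ gives
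\[
h^0(W,H^{a+\ell} \otimes L^m) \ge h^0(\PP^1,\cF_{a,m}(\ell))
\ge \ell \rk\cF_{a,m} - h^1(\PP^1,\cF_{a,m}).
\]
For large $\ell$ this proves \eqref{eq:large} for $W$, with $a+\ell$ in place of $a$.
\end{proof}

For vector bundles, condition (c) can fail only in degrees between $n$ and $r$.

\begin{proposition}
\label{p:growth}
In Setting~\ref{set}, let $L$ support $\pi$ and let $\cG$ be locally free on $X$. Then
$h^i(X,\cG \otimes L^m) = O(m^d)$ for $i < n$ and for $i > r$.
\end{proposition}

\begin{proof}
Write $L|_Y \cong \pi^*A$ with $A$ ample, and put $\cG_k = \omega_Y \otimes \cG^*|_Y \otimes S^k\cN$.
By Theorem~\ref{th:Ottem}(2) and Serre duality on $Y$, for $i < \dim Y$ we have
\begin{equation}
\label{eq:sum}
h^i(X,\cG \otimes L^{\pm m}) \le \sum_{k \ge 0} h^{\dim Y - i}(Y,\cG_k \otimes \pi^*A^{\mp m}).
\end{equation}
Each term on the right is $O(m^d)$, by the Leray spectral sequence of $\pi$. So the sum is $O(m^d)$
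whenever its terms vanish for all $k$ beyond a bound independent of $m$.

Since $\cN$ is ample, $R^j\pi_*\cG_k = 0$ for $j > 0$ and $k \gg 0$. For such $k$, the $k$-th term of
\eqref{eq:sum} vanishes if $\dim Y - i > d$. This settles the case $i < n$.

By Fujita's vanishing theorem \cite[Theorem~1.4.35]{Laz04} on $\PP(\cN)$, there is $k_0$ such that
$H^j(Y,\cG_k \otimes \pi^*A^m) = 0$ for all $j > 0$, $k \ge k_0$ and $m \ge 0$. Thus
$h^i(X,\cG \otimes L^{-m}) = O(m^d)$ for $i < \dim Y = N - r$. Applying this to
$\omega_X \otimes \cG^*$ and using Serre duality on $X$ settles the case $i > r$.
\end{proof}

\begin{theorem}
\label{th:boundary}
Assume Setting~\ref{set}.
\begin{enumerate}
\item If $n > r$, then $\pi$ extends to $X$.
\item If $n = r$ and $L$ supports $\pi$, then $(-1)^r(L^N) \ge 0$, with equality if and only if
$\pi$ extends to $X$.
\end{enumerate}
\end{theorem}

\begin{proof}
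Coherent sheaves on $X$ have finite locally free resolutions, so condition (c) of
Theorem~\ref{th:criterion} can be tested on vector bundles. If $n > r$, then $\dim Y \ge 3$, so a
supporting line bundle exists, and (c) holds by Proposition~\ref{p:growth}. This proves (1).

Let $n = r$. If $\pi$ extends, then $L$ comes from $Z$ and $(L^N) = 0$. Suppose that $\pi$ does not
extend. Let $e$ be the largest dimension of a subvariety $V \subset X$ with
$(L^{\dim V} \cdot V) \ne 0$. By Riemann--Roch, $\chi(X,\cG \otimes L^m)$ is a polynomial of degree
at most $e$ in $m$ for every coherent $\cG$. For $\cG$ locally free, Proposition~\ref{p:growth} gives
\begin{equation}
\label{eq:chi}
(-1)^r\chi(X,\cG \otimes L^m) = h^r(X,\cG \otimes L^m) + O(m^d).
\end{equation}
Since (c) fails, we must have $e > d$. Let $\lambda(\cG)$ be the coefficient of $m^e$ in
$(-1)^r\chi(X,\cG \otimes L^m)$. The function $\lambda$ is additive on exact sequences of coherent
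sheaves, and by \eqref{eq:chi} it is nonnegative on vector bundles. We claim that
\begin{equation}
\label{eq:rank}
\lambda(\cG) = \rk(\cG)\,\lambda(\cO_X) \qquad\text{for every coherent } \cG.
\end{equation}

Let $\cG$ be a globally generated vector bundle. For $b \ge 1$, the bundle $\cG^{\oplus b}$ is
generated by $b\rk(\cG) + N$ sections, and the kernel of the evaluation map is locally free. Hence
$b\lambda(\cG) \le (b\rk(\cG) + N)\lambda(\cO_X)$. Letting $b$ grow, we find
\begin{equation}
\label{eq:ineq}
0 \le \lambda(\cG) \le \rk(\cG)\,\lambda(\cO_X).
\end{equation}
Now let $\cG$ be any vector bundle and $H$ an ample line bundle. The polynomial
$a \mapsto \lambda(\cG \otimes H^a)$ is bounded for $a \gg 0$ by \eqref{eq:ineq}, so it is constant.
Therefore \eqref{eq:ineq} holds for all vector bundles, and \eqref{eq:rank} holds for all powers of
$H$. Write $\cG$ as a quotient of a direct sum of powers of $H$, with kernel $\cG'$. The upper
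bounds \eqref{eq:ineq} for $\cG$ and $\cG'$ add up to an equality, so each is an equality. This
proves \eqref{eq:rank} for vector bundles, and the general case follows by additivity.

Take $V$ of dimension $e$ with $(L^e \cdot V) \ne 0$. Then
$\lambda(\cO_V) = (-1)^r(L^e \cdot V)/e!$ is nonzero, so $V = X$ by \eqref{eq:rank}. Hence $e = N$ and
$(-1)^r(L^N) = N!\,\lambda(\cO_X) > 0$.
\end{proof}

\begin{corollary}
\label{cor:small-base}
In Setting~\ref{set}, if $n = r$ and $d \le r-2$, then $\pi$ extends to $X$.
\end{corollary}

\begin{proof}
We have $\dim Y \ge 2d+2 \ge 4$, so some $L$ supports $\pi$. The class $c_1(L)^{d+1}$ restricts to
zero on $Y$, hence it vanishes in $H^{2d+2}(X,\Q)$ by Theorem~\ref{th:Ottem}(3). Thus $(L^N) = 0$.
\end{proof}

\begin{corollary}
\label{cor:homogeneous}
In Setting~\ref{set}, assume that $X$ is rational homogeneous. If $n > \min\{r,d+1\}$, then $\pi$
extends to $X$. For every other triple $(n,d,r)$ of positive integers, there is a non-extendable
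example with $X$ rational homogeneous.
\end{corollary}

\begin{proof}
By Theorem~\ref{th:boundary} we may assume that $n \ge d+2$. As in the previous proof, some $L$
supports $\pi$, and $c_1(L)^{d+1} = 0$. Let $H$ be ample. By Bott's theorem, a line bundle on $X$
has at most one nonzero cohomology group. So for all $i$ and $a$,
\[
h^i(X,H^a \otimes L^m) \le |\chi(X,H^a \otimes L^m)| = O(m^d).
\]
Every coherent sheaf is a quotient of a sum of powers of $H$, so condition (c) of
Theorem~\ref{th:criterion} follows by descending induction on $i$. The last assertion is
Example~\ref{eg}.
\end{proof}

\section{The base of a morphism that does not extend}
\label{s:base}

In the boundary case the sheaf $R^1\pi_*S^k\cN^*$ need not vanish. We will see that it is negative,
so that a nonzero obstruction $\theta$ forces positivity in the tangent sheaf of $Z$. For ample
divisors this strategy is due to Litt \cite{Lit17,Lit18}. In higher codimension it requires a
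substitute for Kodaira vanishing, which fails for $q$-ample line bundles \cite[Section~9]{Ott12}.

We begin with a lemma. Resolutions of the diagonal were used to study partial positivity in
\cite{Ara04,Tot13}; here they enter through Beilinson's equivalence.

\begin{lemma}
\label{l:support}
Let $P$ be a projective variety, $D \subset P$ an effective Cartier divisor with $\cO_D(D)$
$q$-ample, and $U = P \setminus D$. Let $c > 2q$, and assume that $H^{c+1}(U,-)$ vanishes on
coherent sheaves. Then, for $\cG$ coherent on $U$, every linear form $\varphi$ on $H^c(U,\cG)$
factors through $H^c(W,\cG|_W)$ for some closed subscheme $W \subset P$ contained in $U$.
\end{lemma}

\begin{proof}
First, coherent sheaves on $U$ have finite-dimensional cohomology in degrees $i > q$. Indeed,
extend such a sheaf to a coherent sheaf $\cF$ on $P$ with no local sections supported in $D$. Then
$H^i(U,\cF) = \varinjlim_m H^i(P,\cF(mD))$, and the transition maps are eventually surjective
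because $H^i(D,\cF(mD)|_D) = 0$ for $m \gg 0$.

Embed $P$ in $\PP = \PP^s$. The inclusion $j \colon U \to \PP$ is affine. Put $\cR = j_*\cO_U$. On
the derived category $D_{\mathrm{qc}}(\PP)$ of complexes with quasi-coherent cohomology, the functor
\[
\cF \mapsto H^c(\PP,\cF \otimes^{\mathbf L} j_*\cG)^*
\]
is cohomological and sends direct sums to products. By Brown representability
\cite[Theorem~3.1]{Nee96}, it equals $\Hom(-,\cK)$ for some object $\cK$. We have
\[
H^i(\PP,\cR(a)) = H^i(U,\cO_U(a)), \qquad H^i(\PP,\cK(a)) = H^{c-i}(U,\cG(-a))^*.
\]
The first space is finite dimensional for $i > q$. The second is finite dimensional for $i \le q$,
since then $c - i > q$. The multiplication $\cR \otimes^{\mathbf L} j_*\cG \to j_*\cG$ and the form
$\varphi$ define a morphism $\psi \colon \cR \to \cK$, which sends the section $1$ to
$\varphi \in H^0(\PP,\cK)$.

We show that $\psi$ factors through a bounded complex of coherent sheaves. Let
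$T = \bigoplus_{a=0}^s \cO_\PP(-a)$. By \cite{Bei78} and \cite[Section~3.1]{BvdB03}, the functor
$\mathbf{R}\!\Hom(T,-)$ is an equivalence from $D_{\mathrm{qc}}(\PP)$ to the derived category of
right $\End(T)$-modules. Under it, bounded complexes of coherent sheaves correspond to complexes
with finite-dimensional total cohomology. Let $R \to K$ be the image of $\psi$. It fits in a
commutative square with the map of truncations $\tau_{\le q}R \to \tau_{\le q}K$. So it factors
through the homotopy pushout
\[
C = \operatorname{Cone}\bigl(\tau_{\le q}R \to R \oplus \tau_{\le q}K\bigr).
\]
We have $H^i(C) \cong H^i(K)$ for $i \le q$ and $H^i(C) \cong H^i(R)$ for $i > q$. These spaces are
finite dimensional and almost all zero, which gives the required factorization.

It follows that the map $\cR \to \mathcal{H}^0(\cK)$ factors through a coherent quotient of $\cR$.
A local equation of $D$ acts surjectively on this quotient, so the quotient vanishes near $D$ by
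Nakayama's lemma. Hence there are homogeneous forms $f_1,\dots,f_l$, with no common zero on $D$,
such that $\varphi$ restricts to zero on each affine open set $\{f_i \ne 0\}$. After replacing the
$f_i$ by powers, we have $f_i\varphi = 0$ in $H^0(\PP,\cK(\deg f_i))$. This says that $\varphi$
kills the image of
\[
(f_1,\dots,f_l) \colon \bigoplus_i H^c(U,\cG(-\deg f_i)) \to H^c(U,\cG).
\]
Since $H^c(U,-)$ is right exact, the cokernel of this map is $H^c(W,\cG|_W)$, where $W \subset P$
is defined by the $f_i$.
\end{proof}

For $q = 0$ the next result is Mumford's vanishing theorem \cite{Mum67}.

\begin{theorem}
\label{th:vanishing}
Let $M$ be a $q$-ample line bundle on a normal projective variety $B$ of dimension $b \ge 2q+2$.
Then $H^1(B,M^{-1}) = 0$. In particular, if $\cE$ is an ample vector bundle on a normal projective
variety $V$ and $\rk\cE < \dim V$, then $H^1(V,S^k\cE^*) = 0$ for all $k \ge 1$.
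\end{theorem}

\begin{proof}
The second assertion follows from the first. Take $B = \PP(\cE^*)$ and $M = \cO(-k)$, which is
$(\rk\cE - 1)$-ample by \cite[Proposition~4.1]{Ott12}.

A class $\eta \in H^1(B,M^{-1})$ defines an extension $0 \to \cO_B \to \cV \to M \to 0$. Let
$P = \PP(\cV)$ and $D = \PP(M)$, so that $\cO_D(D) \cong M$. The complement $U = P \setminus D$ is
a bundle of affine lines $p \colon U \to B$, and the extension splits on $U$. Every complete
subscheme of $U$ is finite over $B$. If $U$ contains a complete subvariety of dimension $b$, then
$\eta$ vanishes on a finite cover of $B$. Since $B$ is normal, the trace map then gives $\eta = 0$.

So suppose that all complete subschemes of $U$ have dimension less than $b$. We derive a
contradiction. As $p$ is affine, $H^{b+1}(U,-)$ vanishes on coherent sheaves. By
Lemma~\ref{l:support} with $c = b$, so does $H^b(U,-)$. Choose a line bundle $G$ on $B$ with
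$H^b(B,G) \ne 0$, such as a high negative power of an ample one. Put $\cG^0 = p^*G$ and
$\cG^1 = p^*G \otimes \Omega_{U/B}$. Differentiation along the fibers gives an exact sequence of
$\cO_B$-modules
\[
0 \to G \to p_*\cG^0 \xrightarrow{\ \partial\ } p_*\cG^1 \to 0.
\]
Since $H^b(U,\cG^0) = 0$, the map $\partial \colon H^{b-1}(U,\cG^0) \to H^{b-1}(U,\cG^1)$ has
cokernel $H^b(B,G)$. Let $\varphi$ be a nonzero linear form on $H^{b-1}(U,\cG^1)$ that kills the
image of $\partial$. By Lemma~\ref{l:support} with $c = b-1 > 2q$, it factors through
$H^{b-1}(U,\cG^1/\cJ\cG^1)$, where $\cJ$ is the ideal of a complete subscheme of $U$.

By the Leibniz rule, $\partial$ induces a surjection
$p_*(\cG^0/\cJ^2\cG^0) \to p_*(\cG^1/\cJ\cG^1)$. These are coherent sheaves with support of
dimension at most $b-1$. Therefore the second map in
\[
H^{b-1}(U,\cG^0) \to H^{b-1}(U,\cG^0/\cJ^2\cG^0) \xrightarrow{\ \partial\ } H^{b-1}(U,\cG^1/\cJ\cG^1)
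\]
is surjective. The first is surjective because $H^b(U,\cJ^2\cG^0) = 0$. Hence $\varphi = 0$, a
contradiction.
\end{proof}

We use two further results. The first is Miyaoka's theorem \cite[Corollary~8.6]{Miy87}: if a normal
projective variety $Z$ is not uniruled, then $\Omega_Z$ is nef on a general complete intersection
curve of sufficiently ample divisors. The second is Liu's theorem \cite[Theorem~1.1]{Liu19}: a
projective manifold whose tangent bundle contains a nonzero ample coherent subsheaf is a projective
space. Here a coherent sheaf $\cF$ is ample if $\cO(1)$ is ample on $\PP(\cF)$.

\begin{theorem}
\label{th:base}
In Setting~\ref{set}, assume that $n = r$ and that $\pi$ does not extend to $X$. Then $Z$ is
uniruled. If $\pi$ is smooth, then $Z \cong \PP^d$.
\end{theorem}

\begin{proof}
We may assume that $\pi_*\cO_Y = \cO_Z$. Indeed, a finite image of a uniruled variety is uniruled.
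If $\pi$ is smooth, then $Z$ is smooth and the finite part $Z' \to Z$ of the Stein factorization is
\'etale. It has degree one if $Z' \cong \PP^d$, because $\chi(\cO_{\PP^d}) = 1$.

Take $k$ and $\theta \colon \Omega_Z \to \cK$ from Proposition~\ref{p:obstruction}, where
$\cK = R^1\pi_*S^k\cN^*$. Fix an ample line bundle $A$ on $Z$ and a rational number
$\varepsilon > 0$ such that $\cN\langle -\varepsilon\pi^*A \rangle$ is ample.

Let $\gamma \colon C \to Z$ be a nonconstant morphism from a smooth projective curve, let $V$ be a
normal variety of dimension $r+1$ which is finite over $Y \times_Z C$, and let $M$ be a line bundle
on $C$. Omitting pull-backs to $V$ from the notation, we claim that
\begin{equation}
\label{eq:curve}
H^1(V,S^k\cN^* \otimes M) = 0 \qquad\text{if } \deg M \le k\varepsilon\deg\gamma^*A.
\end{equation}
By the trace map, we may replace $C$ by a finite cover and $V$ by the normalization of a component
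of its base change. So we may assume that $M = M_0^k$. Then $\varepsilon\gamma^*A - M_0$ is nef and
$V \to Y$ is finite,hence $\cN \otimes M_0^{-1}$ is ample on $V$. Now \eqref{eq:curve} follows from
Theorem~\ref{th:vanishing}.

Suppose that $Z$ is not uniruled, and let $C_0 \subset Z$ be a general curve as in Miyaoka's theorem.
The torsion-free sheaf $\cK$ is locally free along $C_0$, and $\theta|_{C_0} \ne 0$. Since
$\Omega_Z|_{C_0}$ is nef, the dual of $\cK|_{C_0}$ is not ample, so its twist by $-k\varepsilon A$ is
not nef. Thus there are a finite map $\gamma \colon C \to C_0$ from a smooth curve and an invertible
quotient $(\gamma^*\cK)^* \to M$ with $\deg M < k\varepsilon\deg\gamma^*A$. This gives a nonzero
section of $\gamma^*\cK \otimes M$.

Let $g \colon V \to C$ be the normalization of the component of $Y \times_Z C$ that dominates $C$.
The base change map $\gamma^*\cK \to R^1g_*S^k\cN^*$ is generically an isomorphism, hence injective.
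So $R^1g_*S^k\cN^* \otimes M$ has a nonzero section. By the Leray spectral sequence, this contradicts
\eqref{eq:curve}. Therefore $Z$ is uniruled.

Now assume that $\pi$ is smooth, and put
\[
\cQ = R^{r-1}\pi_*(\omega_{Y/Z} \otimes S^k\cN).
\]
On every fiber $F$, the group $H^r(F,\omega_F \otimes S^k\cN|_F)$ is dual to
$H^0(F,S^k\cN^*|_F) = 0$. So the direct images in degrees above $r-1$ vanish, and the formation of
$\cQ$ commutes with base change. Relative duality gives $\cK \cong \mathcal{H}om(\cQ,\cO_Z)$. For
$\gamma$ and $M$ as above it also gives
\[
\Hom(\gamma^*\cQ,M) \cong H^1(Y \times_Z C,\, S^k\cN^* \otimes M).
\]
Here $Y \times_Z C$ is a smooth variety of dimension $r+1$. By \eqref{eq:curve}, every invertible
quotient of $\gamma^*\cQ$ has degree greater than $k\varepsilon\deg\gamma^*A$.

Let $\xi$ be the tautological class on $\PP(\cQ)$. It is ample relative to $Z$, and the bound just
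proved shows that $\xi - k\varepsilon A$ is nef. Since $\xi + aA$ is ample for $a \gg 0$, the class
$\xi$ is ample. Finally, $\theta$ corresponds to a nonzero map $\cQ \to T_Z$. Its image is a quotient
of $\cQ$, hence an ample subsheaf of $T_Z$. By Liu's theorem, $Z \cong \PP^d$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thA}]
We may assume that $\dim Z \ge 1$. Uniqueness is part of Proposition~\ref{p:obstruction}. If $\pi$
does not extend, then $n = r$ by Theorem~\ref{th:boundary}(1), and $d \ge r-1$ by
Corollary~\ref{cor:small-base}. The remaining assertions are Theorem~\ref{th:base}.
\end{proof}

\end{document}
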